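\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Pn}{\mathbb P_n}
\newcommand{\Nor}{\mathcal N}
\newcommand{\I}{\mathcal I}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\epsilon}

\title{Posterior Inference in Nonparametric Curved Exponential Families under Sharp Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the posterior distribution in exponential and curved exponential families whose parameter is an unknown function. Normal approximation in total variation generally requires the effective dimension $d$ to be $o(\sqrt n)$. This excludes functions of $k$ variables with fewer than $k/2$ derivatives. We show that normality persists in the supremum norm whenever $d\log d=o(n)$, with an error of the order of the square of the estimation error. In curved families with spline priors, where the log-likelihood need not be concave, ordinary credible bands have asymptotically exact coverage if $d\log^3d=o(n)$ and the approximation error is $o(\sqrt{d/(n\log d)})$. None of these conditions can be weakened. For density estimation with a Mat\'ern process prior we obtain the minimax rate in the supremum norm and valid credible bands, for every positive smoothness and any number of variables. The results rest on a coupling inequality that holds in any norm and does not involve the dimension.
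\end{abstract}

\section{Introduction}

Our purpose is a large sample theory for posterior inference in exponential and curved exponential families indexed by a function. The parametric theory lets the dimension $d$ grow with the sample size $n$ and asks when the posterior is close to a normal law in total variation. Ghosal (2000) treated exponential families and Belloni and Chernozhukov (2014) treated curved ones, under conditions at least as strong as $d^3/n\to0$. Katsevich (2023a) reached $d^2/n\to0$ for exponential families and generalized linear models, and that order cannot be improved in general (Katsevich, 2023b). Belloni and Chernozhukov viewed their results as a theory of sieves without approximation error. Pointing to the Gaussian regression theory of Bontemps (2011), they posed the problem of covering non-Gaussian nonparametric models under sharp conditions.

Total variation is too strong for this problem. Uniform estimation of a function of $k$ variables with smoothness $s$ calls for $d\asymp(n/\log n)^{k/(2s+k)}$ parameters. The condition $d^2/n\to0$ therefore excludes $s<k/2$, and with it a Lipschitz function of three regressors. We work in the supremum norm, which is the norm that governs confidence bands. Let $b_n$ be the approximation error, and put
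\begin{equation}\label{rates}
\eps_n=\sqrt{d\log d/n},\qquad \rho_n=\eps_n+b_n .
\end{equation}
The posterior fluctuates uniformly on the scale $\eps_n$. We show that a posterior draw can be coupled with a Gaussian process so that the two differ uniformly by $O_p(\rho_n^2)$, as soon as $\rho_n\to0$.

We prove this in two settings. The first is density estimation with an untruncated Mat\'ern prior on the log-density. There we also obtain the minimax uniform rate and the validity of credible bands, for all $s>0$ and all $k$. The second is regression in an arbitrary smooth curved exponential family with a spline prior. There credible bands have exact limiting coverage if $d\log^3d=o(n)$ and $b_n=o(\eps_n/\log d)$. A count data model shows that these two conditions, and the condition $\eps_n\to0$, are sharp.

The closest earlier work concerns uniform contraction rates. The general bounds of Gin\'e and Nickl (2011) are not minimax in the supremum norm. Castillo (2014) obtained the minimax rate for truncated wavelet priors on a log-density, with $k=1$ and $s>1$. For such priors Castillo and Nickl (2014) proved normality in a weaker, multiscale topology. Naulet (2022) obtained adaptive rates for priors with independent wavelet coefficients, and allowed low smoothness at the cost of a logarithmic factor. Ordinary credible bands are understood in conjugate Gaussian regression; see Yoo and Ghosal (2016) and Yang, Bhattacharya and Pati (2017). Rosa (2026) studies functionals of the parameter by Stein's method. Frequentist counterparts of our spline results for least squares are in Belloni et al.\ (2015) and Cattaneo, Farrell and Feng (2020). We know of no earlier normal approximation in the supremum norm, or coverage result for ordinary bands, for these non-conjugate posteriors when $s<k/2$. Nor do we know of an earlier proof of the minimax uniform rate for the Mat\'ern prior in density estimation.

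Our main tool compares the posterior with a normal law through a dynamical system that preserves it. Langevin diffusions are used in this way by Huggins and Zou (2017) and Mou et al.\ (2024), and Chen et al.\ (2024) study their discretization in the maximum norm. We use the preconditioned Hamiltonian flow of Beskos et al.\ (2011), with a shared velocity as in Bou-Rabee, Eberle and Zimmer (2020). What is new is that a quarter period of this flow gives a local bound in an arbitrary norm, with no contraction assumption and no dependence on the dimension.

The results have limits. They do not give approximation in total variation, which is false in this range. They do not cover $\sqrt n$-estimable functionals or adaptation to unknown smoothness.

Section 2 states the coupling inequality. Section 3 treats the exponential family, and Section 4 the curved family. Section 5 gives applications and shows that the conditions are sharp. All proofs are in the appendices.

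\medskip\noindent\textbf{Notation.} We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|_\infty$ for the supremum norm of a function, and $C^s$ for the H\"older class. Constants $c,C>0$ do not depend on $n$. The level $1-\gamma\in(0,1)$ is fixed. A quantity involving a posterior draw and a Gaussian variable is $O_p(a_n)$ \emph{under a coupling} if the following holds. For each $\delta>0$ there is $K$ such that, for large $n$ and on a set of samples of probability at least $1-\delta$, some coupling makes the quantity at most $Ka_n$ with probability at least $1-\delta$.

\section{Normal Approximation in an Arbitrary Norm}

Let $V$ be a finite-dimensional Euclidean space, and let $\|\cdot\|$ be any norm on it. Let $\mu$ be a probability measure with density proportional to $e^{-U}$, where $U:V\to(-\infty,\infty]$. Fix a centre $\tilde\eta\in V$ and a positive definite operator $H$, and let $Z\sim\Nor(0,H^{-1})$. Put $B(u)=\{\eta:\|\eta-\tilde\eta\|\le u\}$ and
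\[
N(\eta)=H^{-1}\nabla U(\eta)-(\eta-\tilde\eta),\qquad
\omega(u)=\sup_{\eta\in B(u)}\|N(\eta)\|,\qquad \eps=E\|Z\| .
\]
Thus $N$ vanishes if $\mu=\Nor(\tilde\eta,H^{-1})$.

\begin{theorem}\label{T1}
Let $0<3t\le r$. Suppose that $U$ is twice continuously differentiable near $B(r)$, and that $\omega(u)\le u/8$ for all $u\in[t,r]$. Then $\eta\sim\mu$ and $Z$ can be coupled so that
\[
P\big(\|\eta-\tilde\eta-Z\|>\omega(t)\big)\le 24\,\eps/t+\mu\big(B(r/2)^c\big).
\]
If $U$ is convex, then $\mu(B(r/2)^c)\le 32\,\eps/t$.
\end{theorem}

The dimension has been replaced by the size $\eps$ of the Gaussian vector in the chosen norm. When the likelihood is smooth in that norm, $\omega(u)$ is of order $(u+\eps)^2$. One can then take $r$ constant and $t$ a large multiple of $\eps$. So consistency of the posterior at one fixed radius implies both the rate $\eps$ and normality with error $\eps^2$. For a logconcave posterior, consistency need not be assumed.

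\section{Nonparametric Exponential Family}

Let $X_1,\dots,X_n$ be independent with law $P$ and density $f_0=e^{v_0}$ on the torus $\T=\R^k/\mathbb Z^k$. Let $\Pn$ be their empirical measure. The model is the infinite-dimensional exponential family $f_w=e^w/\int e^w$; see Lenk (1988). Under the prior $\Pi$, $w$ is a real, centred, stationary Gaussian process with $\int w=0$. Its Fourier coefficients have variances $1/\Lambda_\xi$, where
\[
\Lambda_\xi=\kappa_n(1+|\xi|^2)^{\alpha+k/2},\qquad \xi\in\mathbb Z^k\setminus\{0\}.
\]
This is the periodic Mat\'ern process of regularity $\alpha>0$, with a scale parameter $\kappa_n>0$. Its effective dimension is $d=(n/\kappa_n)^{k/(2\alpha+k)}$.

Let $\Pi_n$ be the posterior. We compare it with the Gaussian measure obtained from the quadratic expansion of the log-likelihood,
\[
\Gamma_n(dw)\propto\exp\Big\{n(\Pn-P)w-\frac n2\mathrm{Var}_P(w-v_0)\Big\}\,\Pi(dw).
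\]
Let $\hat v(x)$ be a posterior median of $\log f_w(x)$. Let $R_n$ be the posterior $(1-\gamma)$-quantile of $\|\log f_w-\hat v\|_\infty$. Then $\hat v\pm R_n$ is a credible band for the log-density.

\begin{theorem}\label{T2}
Let $v_0\in C^s$ with $0<s<2\alpha+k$, and put $b_n=d^{-s/k}$ in \eqref{rates}. Suppose that $d\to\infty$ and $d\log d=o(n)$.

(i) Under a coupling of $W\sim\Pi_n$ and $W'\sim\Gamma_n$,
\[
\|\log f_W-\log f_{W'}\|_\infty=O_p(\rho_n^2),\qquad \|\log f_W-\log f_0\|_\infty=O_p(\rho_n).
\]

(ii) If $b_n=o(\eps_n)$, then $R_n$ is of exact order $\eps_n$ in probability, and
\[
\frac{\|\hat v-v_0\|_\infty}{R_n}\le\sqrt{\frac{2\alpha}{2\alpha+k}}+o_p(1).
\]
In particular, the credible band contains $v_0$ with probability tending to one.
\end{theorem}

\begin{remark}
With $\alpha=s$ and $\kappa_n=\log n$ we have $\rho_n\asymp(\log n/n)^{s/(2s+k)}$, the minimax rate in the supremum norm. With the fixed prior $\kappa_n=1$, part (ii) applies whenever $\alpha\le s$. It gives a valid band of width $n^{-\alpha/(2\alpha+k)}\sqrt{\log n}$, without inflating the posterior radius. Neither statement restricts $s>0$ or $k$.
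\end{remark}

\section{Nonparametric Curved Exponential Family}

Let $f(x;\theta)=h(x)\exp(\langle x,\theta\rangle-\psi(\theta))$ be a fixed minimal exponential family with open natural parameter space $\Theta\subset\R^q$. Let $\Psi\subset\R^p$ be a compact box, and let $\theta:\Psi\to\Theta$. We observe independent variables
\[
X_i\sim f\big(\cdot\,;\theta(v_0(z_i))\big),\qquad i=1,\dots,n .
\]
The design points $z_i\in[0,1]^k$ are nonrandom. The function $v_0:[0,1]^k\to\Psi$ is unknown and may depend on $n$.

Partition $[0,1]^k$ into congruent cubes, called cells. Let $B_j$ be the tensor product B-splines of fixed order $m\ge1$ with equally spaced knots. They are indexed by a cube in $\mathbb Z^k$ with $d$ points, they are nonnegative, and they sum to one. The sieve is
\[
v_\eta=\sum_j\eta_jB_j,\qquad \eta\in\Psi^d .
\]
The sample then follows a curved exponential family with $pd$ parameters. This family need not contain the true law, and its log-likelihood need not be concave. We impose the following conditions.

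\begin{itemize}
\item[] \textbf{Assumption A.} The map $\theta(\cdot)$ is three times continuously differentiable, and $|\theta(a)-\theta(a')|\ge c|a-a'|$ on $\Psi$.

\item[] \textbf{Assumption B.} Each cell $Q$ contains at most $Cn/d$ design points, and $\sum_{z_i\in Q}u(z_i)^2\ge c(n/d)\sup_Qu^2$ for every polynomial $u$ of degree less than $m$ in each variable. For a fixed compact set $\Psi_0$ in the interior of $\Psi$, there is $\eta^*\in\Psi_0^d$ with $\|v_{\eta^*}-v_0\|_\infty\le b_n\to0$.

\item[] \textbf{Assumption P.} The logarithm of the prior density $\pi$ is twice continuously differentiable on $\Psi^d$, and $\max_j|\nabla_{\eta_j}\log\pi|\le C\log d$.
\end{itemize}

Assumption A is a pointwise form of the smoothness and identification conditions of Belloni and Chernozhukov (2014). The design condition holds with probability tending to one for an i.i.d.\ design with density bounded above and below, provided $d\log d=o(n)$. If $v_0\in C^s$ is fixed, with $s<m$ and values in the interior of $\Psi$, one can take $b_n=Cd^{-s/k}$. The flat prior satisfies Assumption P.

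Let $\theta_i=\theta(v_0(z_i))$, and let $G_i$ be the Jacobian of $\theta(\cdot)$ at $v_0(z_i)$. Put $e_i=X_i-\psi'(\theta_i)$ and $\I_i=G_i'\psi''(\theta_i)G_i$. With $\mathbf B_i=(B_j(z_i))_j$, define
\[
H=\sum_i\mathbf B_i\mathbf B_i'\otimes\I_i,\qquad
\tilde\eta=H^{-1}\sum_i\mathbf B_i\otimes\{\I_iv_0(z_i)+G_i'e_i\}.
\]
Let $\Pi_n$ be the posterior, $\hat\eta$ any maximizer of the likelihood over $\Psi^d$, and $\hat v=v_{\hat\eta}$.

\begin{theorem}\label{T3}
Suppose that Assumptions A, B and P hold, that $d\to\infty$, and that $d\log d=o(n)$. Under a coupling of $\eta\sim\Pi_n$ and $Z\sim\Nor(0,H^{-1})$,
\[
\|v_\eta-v_{\tilde\eta}-v_Z\|_\infty=O_p(\rho_n^2),\qquad \|v_\eta-v_0\|_\infty=O_p(\rho_n).
\]
Moreover, $\|\hat v-v_{\tilde\eta}\|_\infty=O_p(\rho_n^2)$, and $\|v_Z\|_\infty$ is of exact order $\eps_n$ in probability.
\end{theorem}

The error is negligible relative to the posterior spread when $b_n^2=o(\eps_n)$. So normality does not require the approximation error to be smaller than the sampling error. The choice $d\asymp(n/\log n)^{k/(2s+k)}$ gives the minimax rate for every $s\in(0,m)$.

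Coverage is more demanding. Fix a nonzero $g\in\R^p$, and let $R_n$ be the posterior $(1-\gamma)$-quantile of $\|g'(v_\eta-\hat v)\|_\infty$.

\begin{theorem}\label{T4}
In addition to the conditions of Theorem \ref{T3}, suppose that
\begin{equation}\label{sharp}
d\log^3d=o(n)\qquad\text{and}\qquad b_n=o\big(\sqrt{d/(n\log d)}\big).
\end{equation}
Then $P\big(\|g'(\hat v-v_0)\|_\infty\le R_n\big)\to1-\gamma$.
\end{theorem}

For $v_0\in C^s$ with $0<s<m$, the choice $d\asymp(n\log^2n)^{k/(2s+k)}$ satisfies \eqref{sharp}.

\section{Applications to Models with Functional Parameters}

Assumption A is the only condition that depends on the family of distributions. We verify it in three models, and use a fourth to show that the growth conditions are sharp.

\subsection{Binary Choice}
Let $P(X_i=1)=F(v_0(z_i))$, where $F$ is three times continuously differentiable, with $0<F<1$ and $F'>0$ on $\Psi$. Then $\theta(a)=\log\{F(a)/(1-F(a))\}$ satisfies Assumption A. Links with a non-concave log-likelihood, such as the Cauchy link, are included.

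\subsection{Single Structural Equation}
Let $y=\beta(z)x+u_1$ and $x=\delta(z)'w+u_2$. Here the instruments $w$ are standard normal and independent of $(u_1,u_2)\sim\Nor(0,\Sigma(z))$. The vector $(y,x,w)$ is centred normal. On a box of values of $(\beta,\delta,\Sigma)$ where $\delta\ne0$ and $\Sigma$ is positive definite, its precision matrix is a smooth function of the parameters with a smooth left inverse. Assumption A follows, and Theorem \ref{T4} gives exact bands for $\beta(\cdot)$.

\subsection{Multinomial Model with Moment Restrictions}
Let the outcome $Y$ have finite support and satisfy $E[\varphi(Y,\nu(z))\mid z]=0$, with $\varphi$ three times continuously differentiable in $\nu$. Take a strictly positive probability vector that satisfies the restrictions, and at which $E\varphi\varphi'$ is nonsingular and $E\,\partial_\nu\varphi$ has full column rank. By the implicit function theorem, the nearby restricted vectors form a surface with coordinates $(\nu,\beta)$, where $\beta$ is a nuisance parameter. The log-odds satisfy Assumption A on a small box in these coordinates. So Theorem \ref{T4} gives exact bands for $\nu(\cdot)$ when the true parameter ranges over the interior of that box.

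\subsection{Count Data and Sharpness of the Conditions}\label{count}
Let $X_i$ be Poisson with mean $e^{v_0(z_i)}$. Take $k=m=1$, $\Psi=[-1,1]$ and the flat prior. Each of the $d$ cells contains $\lambda=n/d$ design points, half of them in each half of the cell. Let $v_0=\log(1+b)$ on the left half of each cell and $v_0=\log(1-b)$ on the right half, where $0\le b\to0$. Assumptions A, B and P hold with $b_n\sim b$.

\begin{theorem}\label{T5}
Let $d\to\infty$ in this model.

(i) If $b=0$ and $n=O(d\log d)$, then $\Pi_n(\|v_\eta-v_0\|_\infty\le r)\to0$ in probability for some $r>0$.

(ii) If $(2\log d)^{3/2}\sqrt{d/n}\to\vartheta\in[0,\infty)$ and $b\sqrt{2(n/d)\log d}\to\varkappa\in[0,\infty)$, then
\[
P\big(\|\hat v-v_0\|_\infty\le R_n\big)\to(1-\gamma)^{\,e^{\varkappa}\cosh(\vartheta/3)/\cosh(\vartheta/6)} .
\]
\end{theorem}

By (i), the growth condition in Theorem \ref{T3} is needed even for consistency. The limit in (ii) is below $1-\gamma$ unless $\vartheta=\varkappa=0$. So neither $o(\cdot)$ in \eqref{sharp} can be replaced by $O(\cdot)$.

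\section*{Appendix A: Technical Results}

We use the inequalities of Bernstein, Slepian and Anderson, and Strassen's coupling theorem. Anderson's inequality says that any norm of a centred Gaussian vector increases stochastically with the covariance. We also quote four results.

\begin{lemma}[Lov\'asz and Simonovits, 1993; Gu\'edon, 1999]\label{LS}
If $\mu$ is a logconcave probability measure, $K$ is a closed symmetric convex set and $a\ge1$, then $1-\mu(aK)\le(1-\mu(K))^{(a+1)/2}$.
\end{lemma}

\begin{lemma}[Zaitsev, 1987, Theorem 1.1]\label{Za}
Let $Y_i$ be independent centred vectors in $\R^D$ such that, for all $x,u\in\R^D$ and $l\ge3$,
\[
|E\langle Y_i,x\rangle^2\langle Y_i,u\rangle^{l-2}|\le\tfrac12\,l!\,(\tau|u|)^{l-2}E\langle Y_i,x\rangle^2 .
\]
For each $y>0$, the sum $\sum Y_i$ can be coupled with a centred Gaussian vector of the same covariance so that their distance exceeds $y$ with probability at most $C_De^{-y/(C_D\tau)}$.
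\end{lemma}

\begin{lemma}[Nazarov's inequality; Chernozhukov, Chetverikov and Kato, 2017, Lemma A.1]\label{Na}
If $(Y_1,\dots,Y_D)$, $D\ge2$, is centred Gaussian with all variances at least $\sigma^2$, then
\[
\sup_xP\big(x<\max_jY_j\le x+u\big)\le Cu\sqrt{\log D}/\sigma .
\]
\end{lemma}

\begin{lemma}[Cram\'er; Petrov, 1975, Chapter VIII]\label{Cr}
Let $S_l$ be the standardized sum of $l$ i.i.d.\ variables with skewness $\kappa$ and a moment generating function finite near zero. Let $\bar\Phi$ be the standard normal tail. Then, uniformly in $0\le y\le Cl^{1/6}$,
\[
P(\pm S_l>y)\sim\bar\Phi(y)\exp\{\pm\kappa y^3/(6\sqrt l)\}.
\]
\end{lemma}

\section*{Appendix B: Proofs of Results in Section 2}

\textbf{Proof of Theorem \ref{T1}:} Translate so that $\tilde\eta=0$. Consider the system
\[
\dot x=y,\qquad \dot y=-H^{-1}\nabla U(x)=-x-N(x).
\]
Its vector field is divergence free, and it conserves $U(x)+\frac12y'Hy$. Take the set of initial points for which $x$ stays in the interior of $B(r)$ up to time $\pi/2$. On this set the time-$\pi/2$ map is one-to-one and preserves $\mu\otimes\Nor(0,H^{-1})$. Variation of constants gives
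\[
x(\tau)=x(0)\cos\tau+y(0)\sin\tau-\int_0^\tau\sin(\tau-\sigma)\,N(x(\sigma))\,d\sigma .
\]

Let $u\in[t/2,r/2]$, and suppose that $\|x(0)\|\le u$ and $\|y(0)\|\le u/4$. While $x$ remains in $B(2u)$ and $\tau\le\pi/2$, the formula bounds $\|x(\tau)\|$ by $u+u/4+\omega(2u)\le3u/2$. So $x$ does not leave $B(3u/2)$ before time $\pi/2$. At that time the term in $x(0)$ vanishes, and
\begin{equation}\label{quarter}
\|x(\pi/2)-y(0)\|\le\omega(2u)\le u/4,\qquad \|x(\pi/2)\|\le u/2 .
\end{equation}
Preservation of the measure and Markov's inequality now give
\[
\mu(B(u/2))\ge\mu(B(u))\,P(\|Z\|\le u/4)\ge\mu(B(u))\,(1-4\eps/u).
\]
We may assume that $\delta:=16\eps/t<1$. Apply this bound with $u=r/2,r/4,\dots$, ending with the term that lies in $[t/2,t)$. The losses $4\eps/u$ sum to at most $\delta$, so
\begin{equation}\label{gap}
\mu(B(t/2))\ge(1-\delta)\,\mu(B(r/2)).
\end{equation}

Now draw $x(0)\sim\mu$ and $y(0)=Z$ independently. Let $A=\{\|x(0)\|\le t/2,\ \|Z\|\le t/8\}$. By \eqref{gap}, $P(A^c)\le24\eps/t+\mu(B(r/2)^c)$. On $A$ put $\eta=x(\pi/2)$. Then \eqref{quarter} with $u=t/2$ gives $\|\eta-Z\|\le\omega(t)$. The measure $P(A,\ x(\pi/2)\in\cdot\,)$ is at most $\mu$, because the map is one-to-one and preserves the product measure. On $A^c$, draw $\eta$ from the normalized difference of these two measures. Then $\eta\sim\mu$, which proves the first claim.

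Suppose that $U$ is convex. We may assume that $\delta\le1/2$. Let $p=\mu(B(t/2))$, which is positive. Lemma \ref{LS} with $a=3$ and \eqref{gap} give
\[
p(2-p)\le\mu(B(3t/2))\le\mu(B(r/2))\le p/(1-\delta).
\]
Dividing by $p$ yields $1-p\le\delta/(1-\delta)\le32\eps/t$. $\square$

\section*{Appendix C: Proofs of Results in Section 3}

\textbf{Proof of Theorem \ref{T2}:} Put $\beta=\alpha+k/2$ and $h=d^{-1/k}$, so that $\Lambda_\xi=n\{h^2(1+|\xi|^2)\}^\beta$. Put $\Lambda_0=0$. In this appendix $c$ ranges over $[\underline c,\bar c]=[\min f_0,\max f_0]$, and all estimates are uniform in $c$.

\medskip\noindent\emph{Step 1. Reduction to finite dimension.} The process $w$ is continuous. Its partial sums over $|\xi|\le M$ form a martingale that converges to $w$ in $C(\T)$. The likelihoods defining $\Pi_n$ and $\Gamma_n$ are continuous in $w$ and at most $e^{2n\|w\|_\infty}$. By the theorems of Jensen and Fernique they are uniformly integrable along the partial sums. So, for each sample, the measures defined with the truncated prior converge weakly to $\Pi_n$ and $\Gamma_n$ as $M\to\infty$.

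Choose $M=M_n$ so large that both Prokhorov distances are below $n^{-2}$ with probability at least $1-1/n$, and so that $\sum_{|\xi|>M}n/\Lambda_\xi\le n^{-2}$. By Strassen's theorem, it suffices to construct the couplings for the truncated prior.

Let $V$ be the space of real trigonometric polynomials with frequencies $|\xi|\le M$, including the constants, with the norm $\|\cdot\|_\infty$. Following Silverman (1982), define on $V$ the convex function
\[
U(v)=n\int e^v-n\Pn v+\tfrac12\langle v,\Lambda v\rangle .
\]
Let $v$ have density proportional to $e^{-U}$. Change variables from the constant term of $v$ to $n\int e^v$. This shows that $n\int e^v$ is Gamma$(n,1)$ and that $v-\int v$ has the posterior law.

Define $H$ by $\langle v,Hv\rangle=n\int f_0v^2+\langle v,\Lambda v\rangle$. For a finite signed measure $\m$, let $T\m\in V$ solve $\langle u,HT\m\rangle=n\int u\,d\m$ for all $u\in V$. We identify a function with the measure that has it as density. Then
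\[
H^{-1}\nabla U(v)=T(e^v-\Pn)+v-T(f_0v).
\]
Put $\phi(x)=e^x-1-x$ and substitute $e^v=f_0\{1+v-v_0+\phi(v-v_0)\}$. In the notation of Section 2, this gives
\begin{equation}\label{Nden}
\tilde v=T(f_0v_0)+\zeta,\qquad \zeta=T(\Pn-P),\qquad N(v)=T\{f_0\,\phi(v-v_0)\}.
\end{equation}
The density of $\tilde v+Z$ is proportional to $\exp\{n(\Pn-P)v-\frac n2\int f_0(v-v_0)^2-\frac12\langle v,\Lambda v\rangle\}$. Integrating out the constant term shows that $\tilde v+Z$, with its mean removed, has law $\Gamma_n$.

\medskip\noindent\emph{Step 2. A constant weight.} Let $T_c$ and $Z_c$ be defined as $T$ and $Z$, with $f_0$ replaced by the constant $c$. Then $T_c$ is convolution with the kernel $t_c$ whose Fourier coefficients are $m_c(\xi)=n/(nc+\Lambda_\xi)$. Truncation at $M$ changes $t_c$ uniformly by at most $n^{-2}$. This is negligible in every estimate below, and we suppress it.

Let $\chi$ be smooth, equal to one on $\{|\xi|\le1\}$ and to zero on $\{|\xi|\ge2\}$. Let $S_j$ have multiplier $\chi(2^{1-j}\xi)$. Put $\Delta_0=S_0$, which is the projection on constants, and $\Delta_j=S_j-S_{j-1}$ for $j\ge1$. Choose $J$ with $2^{-J}\asymp h$, and put
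\[
a_j=\min\{1,2^{-2\beta(j-J)}\},\qquad a_j'=\min\{1,2^{-2\beta(J-j)}\}.
\]
On $|\xi|\asymp2^j$, the derivatives of order $l$ of $m_c$ are $O(a_j2^{-jl})$, and those of $1-cm_c$ are $O(a_j'2^{-jl})$. Integration by parts and Poisson summation therefore bound the kernels of $S_j$, $T_c\Delta_j$ and $(1-cT_c)\Delta_j$ by $C2^{jk}(1+2^j|x|)^{-k-2}$ times $1$, $a_j$ and $a_j'$, respectively. Since
\[
cT_c=S_J-\sum_{1\le j\le J}(1-cT_c)\Delta_j+\sum_{j>J}cT_c\Delta_j
\]
and $2\beta>k\ge1$, the first two bounds below follow. The last two follow from $T_c=\sum_jT_c\Delta_j$:
\begin{equation}\label{kernel}
\int|t_c|\le C,\qquad\int|x|\,|t_c(x)|\,dx\le Ch,\qquad\|t_c\|_\infty\le Cd,\qquad t_c(x)=o(d)\ \text{ if }|x|/h\to\infty .
\end{equation}
The same kernel bounds with a slightly wider cutoff give
\begin{equation}\label{blocks}
\|T_c\Delta_j\m\|_\infty\le Ca_j\|\Delta_j\m\|_\infty,\qquad
\|v_0-cT_cv_0\|_\infty\le C\sum_ja_j'2^{-js}\le Cb_n .
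\end{equation}
Here we used $\|\Delta_jv_0\|_\infty\le C2^{-js}$ and $s<2\beta$.

A trigonometric polynomial of degree $2^j$ has supremum at most twice its maximum over a grid of $C2^{jk}$ points. Put $\varepsilon_j^2=2^{jk}(j+1)/n$. The maximal inequalities for bounded and for Gaussian variables give
\[
E\|\Delta_j(\Pn-P)\|_\infty\le C(\varepsilon_j+\varepsilon_j^2),\qquad E\|\Delta_jZ_c\|_\infty\le C\sqrt{a_j}\,\varepsilon_j .
\]
We sum over $j$, using $\alpha>0$. Since $H^{-1}$ is dominated by the covariance of $Z_{\underline c}$, we obtain
\begin{equation}\label{sizes}
E\sup_c\|T_c(\Pn-P)\|_\infty\le C\eps_n,\qquad E\|Z\|_\infty\le E\|Z_{\underline c}\|_\infty\le C\eps_n .
\end{equation}

\medskip\noindent\emph{Step 3. The variable weight.} For every $c$ we have the resolvent identity
\[
T\m=T_c\m+T_c\{(c-f_0)T\m\}.
\]
Evaluate it at $x$, with $c=f_0(x)+o(1)$. By \eqref{kernel} and the uniform continuity of $f_0$, the last term is $o(1)\|T\m\|_\infty$. Taking the supremum over $x$ gives $\|T\m\|_\infty\le2\sup_{c}\|T_{c}\m\|_\infty$ for large $n$. Hence, uniformly in $x$ and $\m$,
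\begin{equation}\label{freeze}
T\m(x)=T_c\m(x)+o(1)\sup_{c'}\|T_{c'}\m\|_\infty\qquad\text{when }c=f_0(x)+o(1).
\end{equation}
In particular $\|Tu\|_\infty\le C\|u\|_\infty$ for bounded $u$, and $\|\zeta\|_\infty=O_p(\eps_n)$. The function $u=v_0-T(f_0v_0)$ satisfies $u=(v_0-cT_cv_0)+T_c\{(c-f_0)u\}$. The same argument and \eqref{blocks} give $\|u\|_\infty\le Cb_n$. Thus $\|\tilde v-v_0\|_\infty=O_p(\rho_n)$.

\medskip\noindent\emph{Step 4. Proof of (i).} Fix $K\ge1$ and work on the event $\|\tilde v-v_0\|_\infty\le K\rho_n$. Put $t=K\rho_n$ and $r=3t$. By \eqref{Nden} and Step 3, $\omega(u)\le Cu^2\le u/8$ on $[t,r]$ for large $n$. Theorem \ref{T1} and \eqref{sizes} give a coupling under which
\[
\|v-\tilde v-Z\|_\infty\le CK^2\rho_n^2
\]
with probability at least $1-C/K$. The map $v\mapsto\log f_v$ ignores constants, is $2$-Lipschitz in the supremum norm, and fixes $v_0$. Both claims in (i) follow.

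\medskip\noindent\emph{Step 5. Proof of (ii).} Let $b_n=o(\eps_n)$. Since $n\int e^v$ is Gamma$(n,1)$, we have $\log f_v=v+O_p(n^{-1/2})$. So $\log f_W=\tilde v+Z+o_p(\eps_n)$ uniformly.

Put $\mathcal K(x,y)=T\delta_y(x)=n\,\mathrm{Cov}(Z(x),Z(y))$. By Step 3 and \eqref{kernel}, uniformly in $x$ and $y$,
\begin{equation}\label{cov}
\mathcal K(x,y)=t_{f_0(x)}(x-y)+o(d),\qquad \int|\mathcal K(x,y)|\,dy\le C .
\end{equation}
Each $Z(x)$ thus has standard deviation $O(\sqrt{d/n})=o(\eps_n)$. It follows that the pointwise medians satisfy $\|\hat v-\tilde v\|_\infty=o_p(\eps_n)$. Therefore
\begin{equation}\label{two}
\|\hat v-v_0\|_\infty=\|\zeta\|_\infty+o_p(\eps_n),\qquad \|\log f_W-\hat v\|_\infty=\|Z\|_\infty+o_p(\eps_n).
\end{equation}

Let $\sigma^2(c)=\int_{\R^k}(c+|u|^{2\beta})^{-1}du$, which is proportional to $c^{-\alpha/\beta}$. Riemann sums and Parseval's identity give
\[
t_c(0)\sim d\,\sigma^2(c),\qquad c\int t_c^2\sim-d\,c\,\frac{\partial\sigma^2(c)}{\partial c}=d\,\frac\alpha\beta\,\sigma^2(c).
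\]
Write $\sigma=\sigma(\underline c)$, the largest value of $\sigma(c)$.

We first bound $\|Z\|_\infty$ from below. Choose $d^{1-o(1)}$ points, at mutual distance at least $h\log d$, within distance $1/\log d$ of a minimizer of $f_0$. By \eqref{cov} and \eqref{kernel}, the values of $Z$ at these points have variances $(\sigma^2+o(1))d/n$ and correlations $o(1)$. Slepian's inequality gives $\|Z\|_\infty\ge(\sqrt2\,\sigma-o_p(1))\eps_n$. With \eqref{two} and \eqref{sizes}, this shows that $R_n\ge(\sqrt2\,\sigma-o_p(1))\eps_n$ and $R_n=O_p(\eps_n)$.

We next bound $\zeta(x)=(\Pn-P)\mathcal K(x,\cdot)$ from above. By \eqref{cov} and \eqref{kernel}, $|\mathcal K|\le Cd$ and, with $c=f_0(x)$,
\[
\int f_0(y)\mathcal K(x,y)^2dy=c\int t_c^2+o(d)\le d\Big(\frac\alpha\beta\sigma^2+o(1)\Big).
\]
Take a grid of mesh $h/\log d$, which has $d^{1+o(1)}$ points. Since $\eps_n\to0$, Bernstein's inequality and a union bound show that $|\zeta|\le(\sqrt{2\alpha/\beta}\,\sigma+o_p(1))\eps_n$ on the grid. By \eqref{freeze} and \eqref{blocks}, the oscillation of $\zeta$ over distances $O(h/\log d)$ is at most
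\[
C\sum_ja_j\min\{1,2^jh/\log d\}\,\|\Delta_j(\Pn-P)\|_\infty+o_p(\eps_n).
\]
The sum has expectation $o(\eps_n)$ by dominated convergence. So the bound on the grid holds for $\|\zeta\|_\infty$. Since $\alpha/\beta=2\alpha/(2\alpha+k)$, part (ii) follows from \eqref{two}. $\square$

\section*{Appendix D: Proofs of Results in Section 4}

Put $\|\eta\|=\max_j|\eta_j|$. Write $j\sim Q$ if $B_j$ does not vanish identically on the cell $Q$. The $m^k$ splines with $j\sim Q$ form a basis of the polynomials on $Q$, and this basis is the same in all cells up to an affine map. Hence
\[
c\max_{j\sim Q}|\eta_j|\le\sup_Q|v_\eta|\le\max_{j\sim Q}|\eta_j| ,
\]
and $\|v_\eta\|_\infty\asymp\|\eta\|$.

Up to a constant, the negative log-likelihood is $L(\eta)=\sum_iL_i(v_\eta(z_i))$, where
\[
L_i(a)=K_i(a)-\langle e_i,\theta(a)-\theta_i\rangle,\qquad
K_i(a)=\psi(\theta(a))-\psi(\theta_i)-\langle\psi'(\theta_i),\theta(a)-\theta_i\rangle .
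\]
The convex hull of $\theta(\Psi)$ is a compact subset of $\Theta$. With Assumption A, this gives $K_i(a)\asymp|a-v_0(z_i)|^2$ and $c\le\I_i\le C$ in the matrix order. It also gives bounded third derivatives of $K_i$, and a uniformly bounded exponential moment of $e_i$. Since $n/d\gg\log d$, Bernstein's inequality shows that $\sum_{z_i\in Q}|e_i|\le Cn/d$ for all cells, with probability tending to one.

By Assumption B, the eigenvalues of $H$ are of order $n/d$. We need the following bound of Demko (1977):
\begin{equation}\label{demko}
\|H^{-1}y\|\le C(d/n)\|y\| .
\end{equation}
To prove it, write $H=C(n/d)(I-E)$ with $0\le E\le1-c$. The matrix $E$ is banded on $\mathbb Z^k$. So each row of $E^l$ has $O((1+l)^k)$ nonzero entries, each at most $(1-c)^l$ in absolute value. Summing the Neumann series gives \eqref{demko}.

The next lemma takes the place of concavity. Its proof is a Peierls argument from statistical mechanics, with the contour chosen by the hole-filling device of elliptic regularity theory.

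\begin{lemma}\label{cons}
Under the conditions of Theorem \ref{T3}, for every fixed $r>0$, $\Pi_n(\|\eta-\eta^*\|>r)\to0$ in probability and $P(\|\hat\eta-\eta^*\|>r)\to0$.
\end{lemma}

\noindent\textbf{Proof:} Let $L_Q$ be the part of $L$ that comes from the cell $Q$. Put $y_Q(\eta)=\sum_{j\sim Q}|\eta_j-\eta_j^*|^2$. We claim that, for some $\delta_n\to0$ and with probability tending to one,
\begin{equation}\label{energy}
c\,y_Q(\eta)-\delta_n\le(d/n)L_Q(\eta)\le C\,y_Q(\eta)+\delta_n\qquad\text{for all }Q\text{ and }\eta\in\Psi^d .
\end{equation}
The terms $K_i$ obey these bounds by Assumption B. The random part of $L_Q$ depends on $m^k$ coordinates and has Lipschitz constant $Cn/d$. For fixed $\delta>0$, take a $\delta$-net of these coordinates, whose size does not depend on $n$. At each point of the net, the random part exceeds $\delta n/d$ in absolute value with probability at most $2e^{-c\delta^2n/d}$. A union bound over the net and the cells proves the claim.

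Work on the event \eqref{energy}, and suppose that $|\eta_{j_0}-\eta^*_{j_0}|>r$. For $l\ge0$, let $A_l$ be the set of indices within distance $lm$ of $j_0$ in the maximum norm. Put $E_l=\sum_{j\in A_l}|\eta_j-\eta_j^*|^2$. As $\Psi$ is bounded, $r^2\le E_l\le C(1+l)^k$, so $E_l$ cannot grow geometrically for long. For each $\kappa>0$ there is therefore an $l\le l_0(r,\kappa)$ with $E_{l+1}\le(1+\kappa)E_l$.

Let $\eta'$ agree with $\eta$ outside $A_l$ and satisfy $|\eta_j'-\eta_j^*|\le\varrho$ on $A_l$. Only cells with an index in $A_l$ are affected, and all their indices lie in $A_{l+1}$. Summing \eqref{energy} over these cells gives
\[
(d/n)\{L(\eta)-L(\eta')\}\ge cE_l-C(E_{l+1}-E_l)-C(1+l_0)^k(\varrho^2+\delta_n).
\]
Choose $\kappa$ small, and then $\varrho$ so small that also $\eta'\in\Psi^d$. For large $n$ the right side is at least $cr^2/2$. So $\eta$ does not maximize the likelihood, which proves the second claim.

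For the first claim, fix $j_0$ and $l\le l_0$, and condition on the coordinates outside $A_l$. The set of $\eta$ just considered has bounded volume, and the set of admissible $\eta'$ has volume bounded below. By Assumption P, the ratio of posterior densities at $\eta$ and $\eta'$ is at most $\exp(-cr^2n/(2d)+C\log d)$. So the first set has posterior probability at most a constant times this quantity. Summing over the $O(d)$ pairs $(j_0,l)$ gives a bound that tends to zero. $\square$

\medskip\noindent\textbf{Proof of Theorem \ref{T3}:} Let $U=L-\log\pi$. Write
\[
h_i=v_\eta(z_i)-v_0(z_i)=\sum_{j'}B_{j'}(z_i)(\eta_{j'}-\eta_{j'}^*)+r_i,\qquad |r_i|\le b_n .
\]
Let $D_i$ be the Hessian of $a\mapsto\langle e_i,\theta(a)\rangle$ at $v_0(z_i)$. It is linear in $e_i$. Taylor's formula gives
\[
\nabla L_i(v_\eta(z_i))=\I_ih_i-G_i'e_i-D_ih_i+O\big((1+|e_i|)|h_i|^2\big).
\]
By Bernstein's inequality, with probability tending to one and for all $j,j'$,
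\[
\Big|\sum_iB_j(z_i)G_i'e_i\Big|+\Big|\sum_iB_j(z_i)B_{j'}(z_i)D_i\Big|\le C\frac nd\eps_n,\qquad
\Big|\sum_iB_j(z_i)D_ir_i\Big|\le C\frac nd\eps_nb_n .
\]
Only $O(d)$ of these sums are nonzero, and each has $O(n/d)$ terms. Work on this event, together with the bound on $\sum_{z_i\in Q}|e_i|$.

By \eqref{demko}, $\tilde\eta=\eta^*+\zeta+O(b_n)$, where $\zeta=H^{-1}\sum_i\mathbf B_i\otimes G_i'e_i$ satisfies $\|\zeta\|\le C\eps_n$. The $j$th block of $H(\eta-\tilde\eta)$ is $\sum_iB_j(z_i)(\I_ih_i-G_i'e_i)$. So \eqref{demko} and the bounds above give
\begin{equation}\label{Ncur}
\|H^{-1}\nabla L(\eta)-(\eta-\tilde\eta)\|\le C(\|\eta-\tilde\eta\|+\rho_n)^2\qquad\text{on }\Psi^d .
\end{equation}
By Assumption P, $\|H^{-1}\nabla\log\pi\|\le C\eps_n^2$. Hence $\omega(u)\le C(u+\rho_n)^2$.

Take $t=K\rho_n$ with $K\ge1$. Take $r$ to be a constant so small that $B(r)$ is interior to $\Psi^d$ and $\omega(u)\le u/8$ on $[t,r]$. The covariance $H^{-1}$ lies between two constant multiples of $(d/n)I$. By Anderson's inequality, $E\|Z\|\le C\eps_n$, and $\|Z\|\ge c\eps_n$ with probability tending to one. Lemma \ref{cons} gives $\Pi_n(B(r/2)^c)=o_p(1)$. So Theorem \ref{T1} yields a coupling with
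\[
\|\eta-\tilde\eta-Z\|\le CK^2\rho_n^2
\]
with probability at least $1-C/K-o_p(1)$. This proves the claims about the posterior.

Finally, by Lemma \ref{cons}, $x:=\|\hat\eta-\tilde\eta\|=o_p(1)$, and $\hat\eta$ is interior with probability tending to one. Then $\nabla L(\hat\eta)=0$, and \eqref{Ncur} gives $x\le C(x+\rho_n)^2$. Therefore $x=O_p(\rho_n^2)$. $\square$

\medskip\noindent\textbf{Proof of Theorem \ref{T4}:} Put $\sigma_n=\sqrt{d/(n\log d)}$. Condition \eqref{sharp} says that $\eps_n^2+b_n=o(\sigma_n)$. Let $F_n$ be the distribution function of $\|g'v_Z\|_\infty$. We first show that
\begin{equation}\label{anti}
\sup_x\{F_n(x+u_n)-F_n(x-u_n)\}\to0\qquad\text{whenever }u_n=o(\sigma_n).
\end{equation}
At each $z$ at most $m^k$ splines are nonzero, and they sum to one. So $g'v_Z(z)$ has variance at least $cd/n$. Replace the supremum by the maximum over a grid with order $d$ points in each cell. This changes it by at most $Cd^{-1/k}\|Z\|=o_p(\sigma_n)$. Lemma \ref{Na}, applied to the $O(d^2)$ grid values and their negatives, gives \eqref{anti}.

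By Theorem \ref{T3} and \eqref{anti}, the posterior distribution function of $\|g'(v_\eta-\hat v)\|_\infty$ differs uniformly from $F_n$ by $o_p(1)$. Hence $F_n(R_n)\to1-\gamma$ in probability.

For the sampling distribution, write $H\zeta=\sum_QS_Q$, where $S_Q=\sum_{z_i\in Q}\mathbf B_i\otimes G_i'e_i$. The $S_Q$ are independent, and each is supported on $pm^k$ coordinates. Their summands are bounded linear images of the $e_i$, which have covariance bounded below and a bounded exponential moment. So Lemma \ref{Za} applies with $\tau=C$. It couples each $S_Q$ with a Gaussian vector to within $C\log d$, outside an event of probability $d^{-2}$. Make these couplings independently across cells.

Each coordinate belongs to at most $m^k$ cells, and $\mathrm{Cov}(H\zeta)=H$. By \eqref{demko} we obtain $Z'\sim\Nor(0,H^{-1})$ with $\|\zeta-Z'\|=O_p(\eps_n^2)$. Thus
\[
\|\hat v-v_0-v_{Z'}\|_\infty=O_p(\eps_n^2+b_n)=o_p(\sigma_n).
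\]
By \eqref{anti}, the distribution function of $\|g'(\hat v-v_0)\|_\infty$ differs uniformly from $F_n$ by $o(1)$. For each $\delta>0$, $R_n$ lies between the nonrandom $(1-\gamma\pm\delta)$-quantiles of $F_n$ with probability tending to one. The result follows. $\square$

\section*{Appendix E: Proofs of Results in Section 5}

\textbf{Proof of Theorem \ref{T5}:} The cell totals $Y_j$ are independent Poisson$(\lambda)$ variables. Under the posterior the $\eta_j$ are independent, with densities on $[-1,1]$ proportional to $\exp\{(Y_j-\lambda)a-\lambda\phi(a)\}$. Here $\phi(a)=e^a-1-a$, which lies between $a^2/3$ and $a^2$.

(i) Let $\lambda\le K\log d$. With probability tending to one, at least $d/2$ cells have $|Y_j-\lambda|\le2\sqrt\lambda$. In such a cell the exponent is at most $3$ everywhere. For $r\le1/2$ it is at least $-1-8\lambda r^2$ on $[r,2r]$. So
\[
\Pi_n(\eta_j>r)\ge\tfrac r2e^{-4}d^{-8Kr^2}.
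\]
Choose $r$ with $8Kr^2\le1/2$. The claim follows from independence.

(ii) Now $\lambda\ge c\log^3d$. With probability tending to one, $\max_j|Y_j-\lambda|\le C\sqrt{\lambda\log d}$ and $\hat\eta_j=\log(Y_j/\lambda)$ for all $j$. Removing the restriction to $[-1,1]^d$ then changes the posterior by at most $Cde^{-c\lambda}$ in total variation. Without that restriction, $\eta_j-\hat\eta_j$ is distributed as $\log(\Gamma_j/Y_j)$, where $\Gamma_j$ is Gamma$(Y_j,1)$.

Fix $y>0$ and define $x=x_n(y)$ by $2d\,\bar\Phi(x)=y$. Then $x\sim\sqrt{2\log d}$ and $x^3/\sqrt\lambda\to\vartheta$. Let $S$ be a sum of $\lambda$ i.i.d.\ nonnegative variables with mean one, variance one and skewness $\kappa$. The event $\pm\log(S/\lambda)>x/\sqrt\lambda$ corresponds to the standardized threshold $x\pm x^2/(2\sqrt\lambda)+O(x^3/\lambda)$. By Lemma \ref{Cr}, its probability is asymptotic to $\bar\Phi(x)\exp\{\pm(\kappa/6-1/2)\vartheta\}$. Hence
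\begin{equation}\label{tails}
P\big(|\log(S/\lambda)|>x/\sqrt\lambda\big)\sim2\bar\Phi(x)\cosh\{(3-\kappa)\vartheta/6\}.
\end{equation}
This holds uniformly over all thresholds $x\sim\sqrt{2\log d}$.

For the posterior, apply \eqref{tails} with $\kappa=2$, with $Y_j$ in place of $\lambda$, and with threshold $x_j=x\sqrt{Y_j/\lambda}$. We have
\[
\bar\Phi(x_j)/\bar\Phi(x)\sim\exp\{-x^2(Y_j-\lambda)/(2\lambda)\}.
\]
The exponents are uniformly bounded, and their mean absolute value is at most $x^2/\sqrt\lambda\to0$. So $\sum_j\bar\Phi(x_j)=(1+o_p(1))\,d\,\bar\Phi(x)$, and
\[
\Pi_n\big(\|\eta-\hat\eta\|\le x/\sqrt\lambda\big)\to\exp\{-y\cosh(\vartheta/6)\}\qquad\text{in probability}.
\]
Put $y_0=-\log(1-\gamma)/\cosh(\vartheta/6)$. For each small $\delta>0$, $\sqrt\lambda R_n$ lies between $x_n(y_0+\delta)$ and $x_n(y_0-\delta)$ with probability tending to one.

For the sampling distribution, note that $\|\hat v-v_0\|_\infty=\max_j|\hat\eta_j|+b+O(b^2)$. Lowering the threshold $x$ by $\sqrt\lambda\,(b+O(b^2))$ multiplies $\bar\Phi(x)$ by $e^{\varkappa}+o(1)$. So \eqref{tails} with $\kappa=1$ gives
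\[
P\big(\|\hat v-v_0\|_\infty\le x/\sqrt\lambda\big)\to\exp\{-y\,e^{\varkappa}\cosh(\vartheta/3)\}.
\]
Take $y=y_0\pm\delta$ and let $\delta\to0$. $\square$

\section*{References}
\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Belloni, A. and V. Chernozhukov (2014). Posterior inference in curved exponential families under increasing dimensions. \emph{Econometrics Journal} 17. arXiv:0904.3132.
\item Belloni, A., V. Chernozhukov, D. Chetverikov and K. Kato (2015). Some new asymptotic theory for least squares series: pointwise and uniform results. \emph{Journal of Econometrics} 186.
\item Beskos, A., F. Pinski, J. M. Sanz-Serna and A. Stuart (2011). Hybrid Monte Carlo on Hilbert spaces. \emph{Stochastic Processes and their Applications} 121.
\item Bontemps, D. (2011). Bernstein--von Mises theorems for Gaussian regression with increasing number of regressors. \emph{Annals of Statistics} 39.
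\item Bou-Rabee, N., A. Eberle and R. Zimmer (2020). Coupling and convergence for Hamiltonian Monte Carlo. \emph{Annals of Applied Probability} 30.
\item Castillo, I. (2014). On Bayesian supremum norm contraction rates. \emph{Annals of Statistics} 42.
\item Castillo, I. and R. Nickl (2014). On the Bernstein--von Mises phenomenon for nonparametric Bayes procedures. \emph{Annals of Statistics} 42.
\item Cattaneo, M., M. Farrell and Y. Feng (2020). Large sample properties of partitioning-based series estimators. \emph{Annals of Statistics} 48.
\item Chen, Y., X. Cheng, J. Niles-Weed and J. Weare (2024). Convergence of unadjusted Langevin in high dimensions: delocalization of bias. Preprint.
\item Chernozhukov, V., D. Chetverikov and K. Kato (2017). Central limit theorems and bootstrap in high dimensions. \emph{Annals of Probability} 45.
\item Demko, S. (1977). Inverses of band matrices and local convergence of spline projections. \emph{SIAM Journal on Numerical Analysis} 14.
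\item Ghosal, S. (2000). Asymptotic normality of posterior distributions for exponential families when the number of parameters tends to infinity. \emph{Journal of Multivariate Analysis} 74.
\item Gin\'e, E. and R. Nickl (2011). Rates of contraction for posterior distributions in $L^r$-metrics, $1\le r\le\infty$. \emph{Annals of Statistics} 39.
\item Gu\'edon, O. (1999). Kahane--Khinchine type inequalities for negative exponent. \emph{Mathematika} 46.
\item Huggins, J. and J. Zou (2017). Quantifying the accuracy of approximate diffusions and Markov chains. \emph{Proceedings of AISTATS}.
\item Katsevich, A. (2023a). Improved dimension dependence in the Bernstein--von Mises theorem via a new Laplace approximation bound. arXiv:2308.06899.
\item Katsevich, A. (2023b). The Laplace approximation accuracy in high dimensions: a refined analysis and new skew correction. arXiv:2306.07262.
\item Lenk, P. (1988). The logistic normal distribution for Bayesian, nonparametric, predictive densities. \emph{Journal of the American Statistical Association} 83.
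\item Lov\'asz, L. and M. Simonovits (1993). Random walks in a convex body and an improved volume algorithm. \emph{Random Structures and Algorithms} 4.
\item Mou, W., N. Ho, M. Wainwright, P. Bartlett and M. Jordan (2024). A diffusion process perspective on posterior contraction rates for parameters. \emph{SIAM Journal on Mathematics of Data Science} 6.
\item Naulet, Z. (2022). Adaptive Bayesian density estimation in sup-norm. \emph{Bernoulli} 28.
\item Petrov, V. V. (1975). \emph{Sums of Independent Random Variables}. Springer.
\item Rosa, P. (2026). Semiparametric Bernstein--von Mises theorems from Stein's method. arXiv:2609.37939.
\item Silverman, B. W. (1982). On the estimation of a probability density function by the maximum penalized likelihood method. \emph{Annals of Statistics} 10.
\item Yang, Y., A. Bhattacharya and D. Pati (2017). Frequentist coverage and sup-norm convergence rate in Gaussian process regression. Preprint.
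\item Yoo, W. W. and S. Ghosal (2016). Supremum norm posterior contraction and credible sets for nonparametric multivariate regression. \emph{Annals of Statistics} 44.
\item Zaitsev, A. Yu. (1987). On the Gaussian approximation of convolutions under multidimensional analogues of S. N. Bernstein's inequality conditions. \emph{Probability Theory and Related Fields} 74.
\end{list}

\end{document}
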